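# Quenching interacting fermions through Dirac and semi-Dirac points: a proof of Kibble-Zurek scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Kibble-Zurek scaling at Dirac and semi-Dirac points survives a weak Hubbard interaction. A staggered potential $t/\tau$ acts on the half-filled honeycomb lattice from $t=-\infty$. The interaction $U$ is small but fixed, and the thermodynamic limit is taken before $\tau\to\infty$. For every real $\theta$, the residual energy at $t=\theta\sqrt\tau$ is asymptotic to $\tau^{-(D+1)/2}$ times an explicit Landau-Zener function, with $D=2$ at the Dirac point and $D=3/2$ at the semi-Dirac point. When $\theta$ is then taken large, the defect density is $A(U)\tau^{-D/2}$. The amplitude is analytic in $U$, and we compute its first-order change. The momentum distribution of the defects is the Landau-Zener one, multiplied by the quasiparticle weight. The proof tilts the Keldysh contour into the complex plane, where a multiscale expansion converges uniformly in $\tau$.

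A system driven across a quantum critical point at a rate $1/\tau$ falls out of its ground state, however large $\tau$ is. According to the Kibble-Zurek (KZ) argument [1,2], the density $n$ of the resulting defects is a power of $\tau$ fixed by equilibrium exponents. Dutta, Singh and Divakaran [3] proposed to test this by sweeping a staggered potential through zero in a honeycomb optical lattice. They found $n\sim\tau^{-1}$ at a Dirac point, and $n\sim\tau^{-3/4}$ at a semi-Dirac point, where the spectrum is linear along one axis and quadratic along the other. Hikichi, Suzuki and Sengupta [4] obtained the anisotropic law for the residual energy in the Kitaev model. Chandran *et al.* [5] recast the KZ prediction as a scaling limit, with time and momentum measured in freeze-out units.

The calculations of Refs. [3,4] rely on independent momentum sectors, which an interaction couples. For any fixed $U$, even the product of $U$ and the freeze-out time $\sqrt\tau$ diverges in the slow limit. Ordinary perturbation theory therefore cannot decide whether the laws survive. Here we prove that they do in the KZ scaling limit, and we determine their amplitudes.

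For interacting systems, the evidence has come largely from scaling arguments and numerical work [5,6,7]. The volume-independent adiabatic theorems of Ref. [8] require a gap. Greenblatt, Lange, Marcelli and Porta [9] controlled weak slow perturbations by an exact Wick rotation, and suggested combining it with the renormalization group for semimetals. Porta, Scola and Singh [10] did so for the response of one-dimensional metals. In equilibrium, Giuliani and Mastropietro [11] constructed the weakly interacting honeycomb semimetal, and Mastropietro [12] treated merging Weyl points. We know of no published proof of the laws of Ref. [3] at nonzero interaction.

In this paper we follow the equilibrium strategy of Refs. [11,12] on a new time contour. Imaginary-time ramps are known to share the KZ exponents [13], but they produce different states. We rotate time only part of the way. The real-time state is then reproduced exactly, while the propagators decay as they do in equilibrium.

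Consider $L\times L$ cells of a periodic honeycomb lattice, with sublattices A and B, and let

$$H(\mu)=\sum_k c_k^\dagger\,[h(k)+g\sigma_x+\mu\sigma_z]\,c_k+U\sum_{\mathbf r}(n_{\mathbf r\uparrow}-\tfrac12)(n_{\mathbf r\downarrow}-\tfrac12),\qquad h=\begin{pmatrix}0&\Delta\\ \bar\Delta&0\end{pmatrix}.\tag{1}$$

The first sum includes spin, and $\Delta(k)=w+e^{ik_1}+e^{ik_2}$.

For $w=1$ there are Dirac points at $K=\pm(2\pi/3,-2\pi/3)$. We then set $g=0$, $D=2$ and $k_\lambda(q)=K+\lambda q$. For $w=2$ they merge into a semi-Dirac point at $K=(\pi,\pi)$. We then set $D=3/2$ and $k_\lambda(q)=K+\lambda q_1(1,1)+\sqrt\lambda\,q_2(1,-1)$. The bond shift $g$ compensates for the displacement of the merging transition by the interaction.

In both cases $\Delta(k_\lambda(q))/\lambda$ has a limit $\Delta_0(q)$ as $\lambda\to0$. Its renormalized form will be

$$\Delta_*=v\Delta_0,\quad |\Delta_0|^2=q_1^2+q_2^2-q_1q_2\quad(w=1),\qquad \Delta_*=-2iv_1q_1+v_2q_2^2\quad(w=2).\tag{2}$$

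We write $h_0,h_*$ for the corresponding matrices. Let $\mathcal N E^D$ be the number of modes per cell with $|\Delta_*|\le E$, counting spin and valleys.

The ramp is $\mu=t/\tau$, and from now on $\lambda=\tau^{-1/2}$. The state $\Psi(t)$ starts at $t=-\infty$ from the vector $\Omega$ in which all A sites are full and all B sites are empty. Superscripts r and g denote averages, as $L\to\infty$, in $\Psi(t)$ and in the instantaneous ground state. We study the residual energy $Q=(\langle H\rangle^{\rm r}-\langle H\rangle^{\rm g})/L^2$, the imbalance $P=\langle N_A-N_B\rangle/L^2$, and the one-particle density matrix $\varrho(k)$ for one spin.

These will be compared with the Landau-Zener problem

$$i\partial_\theta\varphi=[h_*(q)+b\theta\sigma_z]\varphi ,\tag{3}$$

started in its ground state at $\theta=-\infty$. Put $E=|\Delta_*(q)|$ and $\mathcal E=(E^2+b^2\theta^2)^{1/2}$. Let $\varphi^{\rm g}$ be the instantaneous ground state, and $p_E(\theta)=1-|\langle\varphi^{\rm g},\varphi\rangle|^2$.

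**Theorem.** There are $U_0>0$ and analytic functions $g,Z,b$ and $v$ (or $v_1,v_2$) of $|U|\le U_0$ with the following properties. They are real for real $U$. At $U=0$, $g$ vanishes and the others equal 1. For every $U\in[-U_0,U_0]$ and every real $\theta$,

$$\lim_{\tau\to\infty}\tau^{(D+1)/2}\,Q(\theta\sqrt\tau)=2\mathcal N\int_0^\infty \mathcal E\,p_E(\theta)\,d(E^D).\tag{4}$$

If $\theta\ne0$, then at the same time and for every $q$,

$$\lim_{\tau\to\infty}[\varrho^{\rm r}-\varrho^{\rm g}](k_\lambda(q))=Z\big(|\varphi\rangle\langle\varphi|-|\varphi^{\rm g}\rangle\langle\varphi^{\rm g}|\big).\tag{5}$$

We treat both values of $w$ together. The first step is to move the evolution into the complex plane. Fix $t$, put $\mu_1=\max(1,2|\mu|)$, and define $z(s)$ for $s\in\mathbb R$ by

$$z(0)=t,\qquad iz'(s)=a(s)=\frac{a^0(s)}{\max(\mu_1,|z(s)|/\tau)},\qquad a^0(s)=e^{-i\,{\rm sgn}(s)\pi/6}.\tag{6}$$

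The contour consists of two rays that meet at $t$, each at $60^\circ$ to the negative real direction. The parametrization keeps $m(s)=a(s)z(s)/\tau$ bounded.

The free one-particle equation is $f'=-\mathcal Af$, with $\mathcal A=ah+m\sigma_z$. Since $\mathcal A(-s)=\mathcal A(s)^\dagger$, the product $\langle f(-s),f(s)\rangle$ is constant. Hence no nonzero solution decays at both ends.

Let $\Phi_T$ be the Slater determinant of the solutions that decay as $s\to-\infty$, evaluated at $s=-T$. Its direction tends to $\Omega$ as $T\to\infty$, because $a\to0$ there. Evolve it to $s=0$ with the full Hamiltonian and call the result $\Psi_T$.

The evolution is entire in $z$. We may therefore go from $z(-T)$ vertically down to the real axis, and then along that axis to $t$. On the vertical segment, let $r$ be the ratio of the components orthogonal and parallel to $\Omega$. Since $\Omega$ is the nondegenerate top eigenvector of $N_A-N_B$,

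$$r'\le-\frac{|{\rm Re}\,z|}{\tau}\,r+\|H(0)\|(1+r)^2 .$$

So $r$ remains $o(1)$ as $T\to\infty$ at fixed $L$. The real segment is unitary. Thus, for real $U$ and any observable $O$,

$$\langle\Psi(t),O\Psi(t)\rangle=\lim_{T\to\infty}\frac{\langle\Psi_T,O\Psi_T\rangle}{\langle\Psi_T,\Psi_T\rangle}.\tag{7}$$

At finite $T$ this ratio is analytic along the real $U$ axis. By Wick's theorem, its Taylor coefficients are those of a Grassmann integral with covariance $C=(\partial_s+\mathcal A)^{-1}$ and potential $\bar\psi\Sigma_0\psi+V_0$, where

$$\Sigma_0=g\,u(s)\sigma_x,\qquad V_0=U\sum_{\mathbf r}\int ds\,u(s)\,\bar\psi_\uparrow\psi_\uparrow\bar\psi_\downarrow\psi_\downarrow,\qquad u=a\,1_{|s|\le T}.$$

At equal times, $C$ is the mean of its two one-sided limits.

We call $(a,m,u)$ a background. Besides the ramp we need the *frozen* background $a=u=a^0/\mu_1$, $m=a\mu$, whose case $\mu=0$ we call *critical*. For these two we also allow the vertical contour $a^0\equiv1$.

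Let $\lambda_j=\ell^{-j}$. The large constant $\ell$ is fixed first, then two small constants $c_1$ and $\kappa$, and finally $U_0$. The symbol $\lesssim$ hides constants that depend on these choices. A background is *admissible at scale $j$* if $0<a/a^0\le1$, $|u|\le1$ and $m=m_0+J$, where $|m_0|$ is $\lambda_j^2$-Lipschitz and

$$|J|\le c_1\lambda_j,\qquad |m_0|\le2,\qquad |\arg(-m_0)|\le\pi/6,\qquad |a-a^0|+|u-a^0|\le4|m_0| .\tag{8}$$

Here $m_0=0$ is allowed. For $t\le0$ and large $T$, the ramp is admissible with $J=0$ whenever $\lambda_j\ge\lambda$. For $t>0$ we take $J=at/\tau$, which is allowed when $\lambda_j\gg\lambda+\mu$. Frozen backgrounds with $\mu\le0$ are admissible at all scales, and $\mu>0$ reduces to this case by inversion.

We now integrate out the field in momentum shells. We work on the infinite lattice and return to finite $L$ later. Let $\chi$ be smooth and decreasing, equal to 1 on $[0,1]$ and to 0 beyond 2. Put $\chi_0=1$ and $\chi_j=\chi(|\Delta(k)|/\lambda_j)$ for $j\ge1$. Before step $j$, the remaining field has covariance $G_j$ and a potential $V_j$ of degree at least four. The step integrates out the part $\Gamma_j$ of the covariance:

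$$G_j=\chi_jC(1+\chi_j\Sigma_jC)^{-1},\qquad \Gamma_j=(\chi_j-\chi_{j+1})\,C\,(1+\chi_j\Sigma_jC)^{-1}(1+\chi_{j+1}\Sigma_jC)^{-1},\tag{9}$$

$$W_j=-\log\mathbb E_{\Gamma_j}e^{-V_j}={\rm const}+\bar\psi\Pi_j\psi+V_{j+1},\qquad \Sigma_{j+1}=\Sigma_j+\Pi_j .\tag{10}$$

Here $\mathbb E_\Gamma$ is Gaussian convolution. Absorbing $\Pi_j$ into $G_j-\Gamma_j$ gives exactly $G_{j+1}$. In the last step, $j=N$, we replace $\chi_{N+1}$ by zero.

To compute $P$, let $O_0$ be the imbalance of the cell at the origin, at $s=0$. Write the first variation of $W_j$ in the direction $O_j$ as $O_j'=P_j+O_{j+1}$, with $P_j$ the constant term. Then $P=\sum_{j\le N}P_j$. So far these are identities between power series in $U$.

To prove convergence we need norms. Put $\|x\|=|x|$ for $w=1$, and $\|x\|=|x_1+x_2|+(x_1-x_2)^2$ for $w=2$. In both cases $\sqrt{\|x\|}$ is subadditive. A set of points with time extent $d_s$ and spatial diameter $d_x$ is given the weight

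$$e^{2\kappa\lambda_jd_s}\big(1+\sqrt{\lambda_jd_x}\,\big)^8 .\tag{11}$$

For a kernel, which may contain delta functions in time, $|\cdot|_j$ is the weighted $L^1$ norm over all arguments but one, maximized over the fixed argument. For $O_j$ the fixed point is the origin. On two-point kernels this norm is submultiplicative. We put $\|V\|_\gamma=\sum_n\gamma^n|V^{(n)}|_j$, where $V^{(n)}$ is the kernel of degree $n$, and we omit the constant term of $W$.

A dot denotes the difference between two backgrounds. Let $\phi>0$ bound $|\dot a|+|\dot m|+|\dot u|$ and satisfy $\phi(s)\le e^{\kappa\lambda_j|s-s'|}\phi(s')$. In norms with a superscript $\phi$, we replace $2\kappa$ by $\kappa$ and divide by the value of $\phi$ at the fixed time.

One step is controlled by the tree expansion of Ref. [14]. A covariance $\Gamma$ has determinant bound $\gamma$ if every $n\times n$ matrix $\langle e_\nu,e'_{\nu'}\rangle\Gamma(\xi_\nu,\xi'_{\nu'})$, with arbitrary points $\xi,\xi'$ and unit vectors $e,e'$, has determinant at most $\gamma^{2n}$ in modulus. The expansion writes each order of $W$ as a sum over trees. The tree lines carry $\Gamma$, and the other contractions form determinants of this type.

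Let $|\Gamma|_j\le\alpha$ and $\rho=\alpha\gamma^{-2}\|V\|_{5\gamma}$. When $\rho$ is below a numerical constant, Theorem 1 of Ref. [14] and its proof give

$$\|W\|_\gamma\le2\|V\|_{5\gamma},\qquad \|O'-\mathbb E_\Gamma O\|_\gamma\le c_0\rho\|O\|_{5\gamma},\qquad \|\mathbb E_\Gamma O\|_\gamma\le\|O\|_{5\gamma}.\tag{12}$$

Here $c_0$ denotes numerical constants, and for $O$ the tree is rooted at $O$. Our weights do not affect that proof, since the weight of a tree is at most the product of the weights of its vertices and lines.

We also need (12) for differences. Suppose that $|\dot\Gamma|^\phi_j\le\vartheta\alpha$ and $|\dot\Gamma(\xi,\xi')|\le\vartheta\gamma^2\phi(s)$. Interpolate linearly between the two sets of data and differentiate the expansion. The dot falls on a vertex, on a tree line, or on an entry of a determinant.

Each case produces a factor $\phi$ at some point of the tree. We move it to the root using the spare half of the time weights of the undotted factors. The first two cases cost a factor equal to the number of vertices. The third costs the square of the number of fields, which is absorbed because Ref. [14] needs only the radius $4\gamma$. Hence

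$$\|\dot W\|^\phi_\gamma\le c_0\big(\|\dot V\|^\phi_{5\gamma}+\vartheta\|V\|_{5\gamma}\big).\tag{13}$$

The other two bounds in (12) extend in the same way: one factor on the right is dotted, or the whole is multiplied by $\vartheta$.

We next note that, for frozen backgrounds, the shape of the contour is immaterial. Put $y(s)=\int_0^sa$. Every line of a diagram is built from terms $1_{\pm(s-s')>0}\,e^{\mp E'(y(s)-y(s'))}$, with $E'$ bounded away from zero by the cutoff or the mass. Every vertex is integrated with $dy$.

Fix the time of one vertex and the order of the others, and integrate from the outermost vertex inward. Each interval between consecutive times is crossed by a line. It therefore contributes the inverse of a sum of positive energies, whatever the contour. Independence of the contour persists when polynomials in $y$ are inserted. Thus $P_j$, the time moments of $\Pi_j$ and $O_j^{(2)}$, and their $\mu$-derivatives can be computed on the vertical contour. The fixed vertex of $\Pi_j$ only contributes its factor $a$.

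On that contour we use the Fourier transform $\hat\Pi_j(k,\omega;\mu)$. It inherits the symmetries of $H$, because the cutoffs depend only on $|\Delta|$. Inversion, time reversal and particle-hole conjugation give

$$\hat\Pi_j(k,\omega;\mu)=\sigma_x\hat\Pi_j(k,\omega;-\mu)^{\mathsf T}\sigma_x=-\sigma_z\hat\Pi_j(k,-\omega;-\mu)\sigma_z .$$

At $\mu=0$, the diagonal part is therefore scalar and odd in $\omega$, the off-diagonal part is even in $\omega$, and $\partial_\mu\hat\Pi_j\propto\sigma_z$.

At $\omega=0$ the off-diagonal part is a hopping with the lattice symmetries of $h$, and it is real for real $U$. For $w=1$, the threefold rotation forces it to vanish at $K$, with a gradient that is a real multiple of that of $h$. For $w=2$, it is even under $k_1\leftrightarrow k_2$ and is a multiple of $\sigma_x$ at $K$. We may thus define $g_j$ by $\hat\Sigma_j(K,0;0)=g_j\sigma_x$, and $g_j=0$ when $w=1$.

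The tilt of the contour enters through the free propagator. Let $\tilde\chi$ be a smooth cutoff that equals 1 on the support of $\chi_j-\chi_{j+1}$ and is supported on a slightly larger shell. Put $\Lambda(s)=\lambda_j+|m_0(s)|$ and $F=h/|\Delta|-\sigma_z$. Then

$$F\mathcal A=(a|\Delta|-m)+(a|\Delta|+m)\,h\sigma_z/|\Delta| ,$$

and $h\sigma_z/|\Delta|$ is unitary and anti-Hermitian. By (8), the Hermitian part of $F\mathcal A$ on the shell is at least

$$(\cos\tfrac\pi6-\sin\tfrac\pi6)(|a\Delta|+|m_0|)-2|J|\gtrsim\Lambda .$$

So the indefinite form $\langle f,Ff\rangle$ decreases along solutions at a rate $\gtrsim\Lambda|f|^2$, while $|\mathcal A|\lesssim\Lambda$. This is the Lyapunov criterion for an exponential dichotomy [15].

Indeed, the form stays positive on one solution and negative on another, and on both its modulus is comparable to $|f|^2$. The first solution decays forward, the second decays backward, and the angle between them is bounded below. Hence $|C(k;s,s')|\lesssim\exp(-c|\int_{s'}^s\Lambda|)$ for some $c>0$.

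By $\partial_kC=-C\,a\,\partial_kh\,C$, all derivatives in the scaled momentum $q$, where $k=k_{\lambda_j}(q)$, obey such a bound too. Using the Lipschitz condition and taking $\kappa$ small, we obtain

$$|\tilde\chi\Lambda C|_j+|\tilde\chi\,\partial_sC|_j\lesssim1 .\tag{14}$$

If $|m_0|\ge\lambda_j/2\ell$ everywhere, the same holds on the whole support of $\chi_j$, so that step $j$ can be the last.

We can now run the induction. Put $\epsilon_j=|U|\lambda_j^{1/4}$ and $\gamma_j^2={\rm const}\cdot\lambda_j^{D-1/20}$. Assume for the moment that $|g_i|\le c_1\lambda_i$ for $i\le j$. We claim that, for complex $|U|\le2U_0$ and all admissible backgrounds,

$$\begin{gathered}\|V_j\|_{5\gamma_j}\lesssim\epsilon_j\lambda_j\gamma_j^2,\qquad |\Pi_j|_j\lesssim\epsilon_j\lambda_j,\qquad |P_j|\lesssim\lambda_j^D,\\ |O^{(2)}_{j+1}-O^{(2)}_j|_j\lesssim\epsilon_j,\qquad \|O_j^{(\ge4)}\|_{5\gamma_j}\lesssim\epsilon_j\gamma_j^2 .\end{gathered}\tag{15}$$

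We also claim that differences obey the same bounds, divided by $\lambda_j$, in the $\phi$-norms. In particular, $|\dot P_j|\lesssim\lambda_j^{D-1}\phi(0)$.

Suppose this holds for the earlier steps $i<j$. In the critical background, split $\Pi_i$ into its zeroth time moment and a remainder. The remainder has the form $X\partial_s$ with $|X|_j\lesssim|\Pi_i|_i/\lambda_i\lesssim\epsilon_i$, by the exponential weight.

The zeroth moment is $a^0\hat\Pi_i(k,0;0)$, and

$$\big|\tilde\chi\,[\hat\Pi_i(k,0;0)-\hat\Pi_i(K,0;0)]\big|_j\lesssim\epsilon_i\lambda_j .$$

This follows because $\tilde\chi\,(e^{i(k-K)\cdot x}-1)$ has norm $\lesssim\lambda_j\|x\|(1+\lambda_j\|x\|)^3$. For $w=1$ each valley is treated separately. For $w=2$ we first symmetrize under $x_1\leftrightarrow x_2$.

Any admissible background differs from the critical one by a function $\phi\lesssim\Lambda$, so $|\dot\Pi_i|_i^\phi\lesssim\epsilon_i$. The halved time weight at scale $i$ is still much stronger than the full one at scale $j$. Summing over $i$ gives

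$$\tilde\chi\Sigma_j=\tilde\chi\,(a^0g_j\sigma_x+X_1\partial_s+X_2\Lambda),\qquad |X_1|_j+|X_2|_j\lesssim|U|+|g| .\tag{16}$$

By (14), $|\tilde\chi\Sigma_jC|_j\le\frac12$ when $c_1$ and $U_0$ are small. The Neumann series in (9) converge, and

$$|\Gamma_j|_j\lesssim\lambda_j^{-1},\qquad \sup|\Gamma_j|\lesssim\lambda_j^D .\tag{17}$$

The second bound uses that the shell has area $\lesssim\lambda_j^D$. The resolvent identity, with $|\dot\Sigma_j|^\phi_j\lesssim1$, gives the bounds on $\dot\Gamma_j$ with $\vartheta\lesssim1/\lambda_j$.

The determinant bound needs a separate argument, because $\Gamma_j$ jumps at equal times. We use Theorem 1.3 of Pedra and Salmhofer [16]. It says that a kernel $\langle v_\xi,v'_{\xi'}\rangle$, possibly multiplied by $1_{s>s'}$ or $1_{s\ge s'}$, has determinant bound $\sup\max(\|v\|,\|v'\|)$, and that the bounds of such terms add.

Write $\Gamma_j(k)=(\chi_j-\chi_{j+1})f$. As a function of $s$, $f$ has a unit jump at $s'$ and $L^1$ norm $\lesssim1/\lambda_j$. By (9) and (14), the rest of its derivative is bounded in $L^1$ and $L^\infty$. Subtract $1_{s>s'}e^{-|s-s'|}$, with the value $\frac12$ at $s=s'$. This term is of the permitted form.

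The remainder $f_1$ is continuous, with $|\hat f_1(\omega)|\lesssim(\lambda_j+|\omega|)^{-1}$ and $\|\omega\hat f_1\|_2\lesssim1$. Put $\beta(\omega)^2=(\lambda_j+|\omega|)(1+|\omega|)$. Then $f_1$ is the inner product of $e^{-i\omega s}/\beta$ and $\beta\hat f_1$, whose squared norms are both $\lesssim j+1$. Integration over the shell gives a squared determinant bound $\lesssim(j+1)\lambda_j^D$, which is at most $\gamma_j^2$. This representation survives the linear interpolation used for (13).

Thus (12) and (13) apply, with $\rho\lesssim\epsilon_j$. Changing the radius from $\gamma_j$ to $5\gamma_{j+1}$ multiplies terms of degree at least four by at most $(5\gamma_{j+1}/\gamma_j)^4$. So each step multiplies $\|V_j\|_{5\gamma_j}/\gamma_j^2$ by at most $c_0\ell^{-(D-1/20)}$. Since $D\ge3/2$, we can fix $\ell$ so that this factor is below $\frac12\ell^{-5/4}$.

The same contraction acts on $O_j^{(\ge4)}$, whose source is $O(\epsilon_j)$. It also acts on the differences, whose sources are $1/\lambda_j$ times the undotted bounds. Finally,

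$$P_j=-{\rm tr}\,O_j^{(2)}\Gamma_j+O(\epsilon_j\gamma_j^2).$$

This proves (15) and its version for differences. The constants in (17) do not depend on those in (15) once $U_0$ is small, so the induction closes. All quantities are analytic in $U$ and in $J\in L^\infty$.

For $w=2$ we must still choose $g$. Suppose that $g$ has been expressed as an analytic function of $(U,g_j)$ for $|g_j|<c_1\lambda_j$. Since $g_{j+1}=g_j+O(\epsilon_j\lambda_j)$, Rouché's theorem expresses $g_j$ analytically through $(U,g_{j+1})$ for $|g_{j+1}|<c_1\lambda_{j+1}$. Set $g_n=0$ and let $n\to\infty$ along a subsequence, using Montel's theorem. This gives an analytic $g(U)$, real for real $U$, with $|g_j|\lesssim\epsilon_j\lambda_j$ for all $j$.

We next show that modes above the freeze-out scale follow the ramp. Put $\eta=(\tau\mu_1^2\lambda_j^2)^{-1}$. We claim that

$$|P_j^{\rm r}-P_j^{\rm g}|\lesssim\lambda_j^D\,\eta^{7/4},\tag{18}$$

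where g now labels the frozen background. By (15) we may assume that $\eta$ is small.

The two backgrounds differ by $O(\eta\lambda_j^2|s|)$. For $|s|\le s_*=2\log(1/\eta)/(\kappa\lambda_j)$, they differ only by $J=-ia\,y/\tau$. By the bound on $\dot P_j$, removing the difference for $|s|>s_*$ costs $O(\lambda_j^D\eta^2)$. By Cauchy's estimate, the terms beyond first order in $J1_{|s|\le s_*}$ are $O(\lambda_j^D\eta^2\log^2\eta)$.

In the linear term we restore the whole of $J$, again at a cost $O(\lambda_j^D\eta^2)$. That term can then be computed on the vertical contour, where $J$ is odd in $s$. It vanishes there, because time reversal makes $P_j$ invariant under $m(s)\to m(-s)$. This proves (18).

For $\theta\le-1$, take $N$ to be the largest index with $\lambda_N\ge\min(1,|\mu|)$. The mass then allows step $N$ to be the last, and summing (18) gives

$$|P^{\rm r}-P^{\rm g}|\lesssim\lambda^D|\theta|^{D-7/2}.\tag{19}$$

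Now let $\theta$ range over a compact set. Choose $R\gg1+|\theta|$, and let $N$ be the largest index with $\lambda_N\ge R\lambda$. By (18), the steps $j<N$ contribute $O(\lambda^DR^{D-7/2})$ to $P^{\rm r}-P^{\rm g}$. The last covariance is $G_N=\chi_N\mathcal D^{-1}$, with $\mathcal D=C^{-1}+\chi_N\Sigma_N$. Here the Neumann series need not converge, because the mass vanishes or has the wrong sign near $s=0$. We invert $\mathcal D$ through its scaling limit.

Take a sequence $\tau\to\infty$ along which $\theta$, $q$, $\lambda_N/\lambda$ and $U$ converge, the last to a real value. Put $\hat s=\lambda s$ and $\hat z=\lambda z$. Acting from either side on smooth compactly supported functions of $\hat s$,

$$\lambda^{-1}\Sigma_N(k_\lambda(q))\to\zeta\,\partial_{\hat s}+a^0\,[h'(q)+\zeta'\hat z\,\sigma_z]\quad\text{in }L^1 .\tag{20}$$

To prove this, note that by the derivation of (16) the contribution of $\Pi_i$ is dominated by $\epsilon_i$. It is therefore enough to treat fixed $i$ and $\hat s\ne0$. Near $s$, the ramp differs by $O(|s-s'|/\tau)$ from the frozen background with the complex potential $z(s)/\tau$. This changes $\Pi_i$ by $O(1/\tau)$. Taylor expansion in $k-K$, $s-s'$ and $z/\tau$ then produces the moments determined above. The zeroth moments at $K$ add up to $g_N=o(\lambda)$.

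The coefficients in (20) are convergent sums of equilibrium moments. They are analytic in $U$ and of order $U$. We define

$$Z=(1+\zeta)^{-1},\qquad h_*=Z(h_0+h'),\qquad b=Z(1+\zeta').\tag{21}$$

By the symmetries, $Z$ and $b$ are real for real $U$, and $h_*$ has the form (2). Where $\chi_N=1$, the limit of $\mathcal D/\lambda$ is $(ZC_*)^{-1}$, with $C_*$ the propagator of (3) on the scaled contour. Where $0<\chi_N<1$, the same holds with intermediate real parameters. By the remark after (6), these limiting operators have no solution decaying at both ends.

Let $I=\{|s|\le\tau\lambda_N\}$ and $Y=\lambda_Na\,1_I\sigma_z$. The operator $\mathcal D-Y$ has a mass in the cone (8) of modulus $\gtrsim\Lambda$ everywhere, up to the small term $J$. So (14) and (16) give it an inverse $\tilde G$, with $U_0$ independent of $\theta$.

In scaled variables, $\tilde G(\cdot,s')$ has bounded variation and decays exponentially. By compactness, (20) and uniqueness of the decaying solution, it converges in $L^1$ to the inverse of the limiting operator. Therefore $1_I\tilde GY$ converges in Hilbert-Schmidt norm. The identity plus its limit is injective, and hence invertible. For large $\tau$ we obtain

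$$\mathcal D^{-1}=\tilde G-\tilde GY(1+1_I\tilde GY)^{-1}1_I\tilde G .\tag{22}$$

Since the sequence was arbitrary, the resulting bounds are uniform on the compact set of $\theta$, and for $U$ in a complex neighbourhood of $[-U_0,U_0]$.

The weight (11) provides four bounded $q$-derivatives of (22), so $G_N$ is summable in space. The bounds (17) hold without weights, with constants that depend on $R$. The squared determinant bound is $O(\lambda^D\log\tau)$, which is below $\gamma_N^2$ for large $\tau$. Since $\rho=O(\epsilon_N)\to0$, the last step converges, and

$$|\Pi_N|=o(\lambda),\qquad P_N=-{\rm tr}\,O_N^{(2)}G_N+o(\lambda^D).\tag{23}$$

For the frozen background with $\mu\ne0$, the shells can instead be continued down to $\lambda_j\asymp|\mu|$. They contribute $O(\lambda^D)$ in total. Thus $P^{\rm r}-P^{\rm g}=O(\lambda^D)$ uniformly on compact sets of $\theta$. For fixed $\theta\ne0$ there are boundedly many such shells, and on them $|\Sigma_j-\Sigma_N|=o(\lambda)$. So the Neumann series for $G_N$ converges directly, and the same limit and (23) hold.

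We need convergence at equal times as well. We have

$$G_N^{\rm r}-G_N^{\rm g}=-\chi_N\mathcal D_{\rm r}^{-1}(\mathcal D_{\rm r}-\mathcal D_{\rm g})\mathcal D_{\rm g}^{-1}.$$

The middle factor is $O(\lambda(1+\lambda|s|))$, and $\partial_s\mathcal D_{\rm r}^{-1}$ has bounded norm. The difference is therefore locally Lipschitz in $\hat s$, and it converges locally uniformly.

Let us verify that these series compute the physical quantities. Fix $\tau$ and $t$, so that the number of steps is finite. On the torus, every line is replaced by its periodization. For the Gibbs state of $H(\mu)$, on the vertical contour, the same holds in the time direction with alternating signs.

Periodization commutes with products of kernels and with tree lines, and it does not increase unweighted norms. It changes the entries of the determinants by amounts that vanish for large sizes. The Gram representations persist, with sums in place of integrals. By induction on $j$ and dominated convergence in the tree expansion, the finite-size kernels differ from the periodized ones by $o(1)$ in unweighted norm. This holds uniformly in $U$ and $T$.

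For large sizes, all the series thus converge to analytic functions on a neighbourhood of $[-U_0,U_0]$. They have the same Taylor series as the ratio in (7), or as the Gibbs average, so they agree with these on the whole interval. We let $T\to\infty$, using Vitali's theorem, or let the temperature tend to zero, and then let $L\to\infty$. This shows that the thermodynamic limits exist, and that the frozen background describes the ground state.

We can now read off the results. Given $q$, choose $R$ so large that $\chi_N(k_\lambda(q))=1$. This mode is untouched before the last step, so its exact propagator is $G_N-G_N\Pi_NG_N=G_N+o(1)$. At equal times the exact propagator is $\frac12-\varrho$. Applied to the two-level system (3), Eq. (7) gives $C_*(0,0)=\frac12-|\varphi\rangle\langle\varphi|$. This proves (5).

By (15), the kernel $O_N^{(2)}$ is concentrated at distances much smaller than the freeze-out scales, and it differs by $o(1)$ between the two backgrounds. By inversion and time reversal, its zeroth moment at $K$ tends to a multiple $Z_M\sigma_z$.

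To find $Z_M$, differentiate the exact frozen propagator with respect to $\theta$, on the vertical contour, for $-2\le\theta\le-1$. This inserts $O_0$ at all points and times, so the derivative tends to $-Z^2Z_MC_*\sigma_zC_*$. The propagator itself tends to $ZC_*$, whose derivative is $-Zb\,C_*\sigma_zC_*$. Hence $ZZ_M=b$.

Let $\mathcal L_E(\theta)=\langle\varphi,\sigma_z\varphi\rangle-\langle\varphi^{\rm g},\sigma_z\varphi^{\rm g}\rangle$. In the adiabatic expansion of (3), the first correction to the Bloch vector is $O(\mathcal E^{-2})$ and is perpendicular to the plane in which the field turns. The next is $O(\mathcal E^{-4})$. So $\mathcal L_E$ and $p_E$ are $O(\mathcal E^{-4})$ for $\theta$ bounded above, and $O(E^{-4})$ for all $\theta$.

The region $0<\chi_N<1$ therefore contributes $O(\lambda^DR^{D-4})$ to $P^{\rm r}-P^{\rm g}$. Letting $\tau\to\infty$ in (23), and then $R\to\infty$, we find for $\theta\ne0$

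$$\lambda^{-D}(P^{\rm r}-P^{\rm g})\to b\,\mathcal N\int_0^\infty\mathcal L_E(\theta)\,d(E^D).\tag{24}$$

The residual energy follows from the exact relation $dQ/d\mu=P^{\rm r}-P^{\rm g}$. Its integrated form passes to infinite volume by bounded convergence. As $t\to-\infty$, the variational principle gives $P^{\rm g}\to2$, and (19) then gives $P^{\rm r}\to2$. Both states thus approach $\Omega$ locally. Also $\mu(P^{\rm r}-P^{\rm g})\to0$ by (19), so $Q\to0$.

Since $D<5/2$, the bound (19) is integrable at $\theta=-\infty$. Dominated convergence lets us integrate (24), with $d\mu=\lambda\,d\theta$. Finally, $\partial_\theta(2\mathcal Ep_E)=b\mathcal L_E$ by (3). This gives (4) and completes the proof. ∎

Let us first apply the theorem to the Dirac point. If the ramp stops at $t=\theta\sqrt\tau$, the energy (4) is conserved from then on. In particular, a ramp that ends at the critical point leaves $Q\sim\tau^{-3/2}$.

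Beyond the critical point, (4) is the energy of particle-hole pairs of energy $2\lambda\mathcal E$, present with probability $p_E$. A pair at rest costs $2b\mu$, so we define the defect density as $n=Q/(2b\mu)$. As $\theta\to\infty$, the Landau-Zener formula [17] gives $p_E\to e^{-\pi E^2/b}$. The bound $p_E=O(E^{-4})$ justifies the passage to the limit, and

$$\lim_{\theta\to\infty}\lim_{\tau\to\infty}\tau^{D/2}n=\mathcal N\,\Gamma(1+D/2)\,(b/\pi)^{D/2},\tag{25}$$

where $\Gamma$ is now Euler's function. By (24), the imbalance $(P^{\rm r}-P^{\rm g})/2b$ has the same limit. For $w=1$ we have $\mathcal N=2/(\sqrt3\pi v^2)$, so that in this sense

$$n\simeq\frac{2b}{\sqrt3\,\pi^2v^2}\,\frac1\tau .\tag{26}$$

In an optical lattice the defects can also be resolved in momentum. By (5), in the same limit, the excess occupation of the A sublattice near each node is $Z\exp(-\pi|\Delta_*(q)|^2/b)$ per spin. The peak keeps its Landau-Zener shape, and its height measures the quasiparticle weight.

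We turn to the semi-Dirac point, located at the hopping $2+g(U)$. A ramp that ends there leaves $Q\sim\tau^{-5/4}$. Evaluating (25) with the anisotropic dispersion (2) gives

$$n\simeq\frac{\Gamma(1/4)}{4\pi^{9/4}\,v_1\sqrt{v_2}}\left(\frac b\tau\right)^{3/4}.\tag{27}$$

In both cases the only first-order contribution to $\Sigma$ is the Hartree term, which vanishes at $\mu=0$. So $g$, $Z-1$ and the changes in $v,v_1,v_2$ are $O(U^2)$, while

$$b=1-\frac U2\int\frac{d^2k}{(2\pi)^2}\,\frac1{|\Delta(k)|}+O(U^2).\tag{28}$$

A weak repulsion screens the staggered potential and slows the effective ramp. It lowers the defect density by the factor $b^{D/2}$ to first order, and it leaves the exponent unchanged.

In conclusion, we have proved the Dirac and semi-Dirac KZ laws for the honeycomb Hubbard model at fixed weak coupling and in infinite volume. The result includes the scaling functions of the residual energy and of the momentum distribution. The interaction enters them only through a few equilibrium constants.

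The order of limits in (25) is part of the statement. We have not controlled the later stage in which $\mu$ grows to order one and the defects may collide with each other. Nonlinear ramps are not treated, nor are quadratic band crossings in two dimensions, where $D=1$ and the contraction behind (15) fails.
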